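\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[margin=2.6cm]{geometry}

\newcommand\R{{\mathbf{R}}}
\newcommand\Z{{\mathbf{Z}}}
\newcommand\bigO{{\mathcal{O}}}
\newcommand\tO{{\widetilde O}}
\newcommand\curl{\operatorname{curl}}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Regularity and blowup for supercritical Navier-Stokes]{Global regularity and blowup for logarithmically supercritical hyperdissipative Navier-Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $d\geq 3$. We study the system $\partial_t u+(u\cdot\nabla)u=-D^2u-\nabla p$, $\nabla\cdot u=0$ on $\R^d$, where the symbol $m$ of the Fourier multiplier $D$ satisfies $|\xi|^{(d+2)/4}/g(|\xi|)\leq m(\xi)\leq C|\xi|^{(d+2)/4}$ at high frequencies. Under the usual monotonicity assumptions on $g$, we prove global regularity whenever $\int_1^\infty \frac{\log(2+g(s))}{s g(s)^2}\,ds=\infty$. This passes the barrier $\int_1^\infty\frac{ds}{sg(s)^2}=\infty$, which was identified by Tao and reached by Barbato, Morandin and Romito. In the other direction, we show that the result does not extend to all powers of the logarithm: for $d=3$, $g(s)=\log^A(e+s)$ and $A$ large, there is a symbol in this class for which a smooth compactly supported datum blows up in finite time, with the true nonlinearity and no force.
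\end{abstract}

\maketitle

\section{Introduction}

Fix a dimension $d\geq3$, and consider the Cauchy problem
\begin{equation}\label{ns}
\begin{split}
\partial_t u+(u\cdot\nabla)u&=-D^2u-\nabla p\\
\nabla\cdot u&=0\\
u(0,x)&=u_0(x)
\end{split}
\end{equation}
on $\R^d$. The datum $u_0$ is a divergence-free test function, and $D$ is the Fourier multiplier attached to a non-negative, even, measurable symbol $m$ bounded by a polynomial. The energy method (see \cite{tao}) gives a unique smooth solution $u\in C([0,T_*);H^\infty)$. If $T_*<\infty$, then $\|u(t)\|_{H^{d+2}}\to\infty$ as $t\to T_*$, and we say that $u$ \emph{blows up}.

The symbol $m(\xi)=|\xi|^{(d+2)/4}$ is critical for the energy, and it admits no blowup \cite{lions}. Tao \cite{tao} proved that the same holds if $m(\xi)\geq|\xi|^{(d+2)/4}/g(|\xi|)$ for large $\xi$, where $g$ is non-decreasing and $\int_1^\infty\frac{ds}{sg(s)^4}=\infty$. He predicted that
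\begin{equation}\label{barrier}
\int_1^\infty\frac{ds}{s g(s)^2}=\infty
\end{equation}
should suffice, and described \eqref{barrier} as a barrier, beyond which one would have to prevent the energy from concentrating into small balls. The prediction was confirmed by Barbato, Morandin and Romito \cite{bmr}. They point out that, in view of \cite{tao-av}, the condition \eqref{barrier} is optimal for general nonlinearities with the same scaling. (For a \emph{fixed} datum one can lower the exponent by an amount depending on the datum \cite{ch}; our concern is with symbols that work for all data.)

Our first result is that the Euler nonlinearity allows one to cross this barrier.

\begin{theorem}\label{main}
Let $g:\R^+\to\R^+$ be non-decreasing, with $s^{(d+2)/4}/g(s)$ eventually non-decreasing, and with
\begin{equation}\label{cond}
\int_1^\infty\frac{\log(2+g(s))}{s g(s)^2}\,ds=\infty.
\end{equation}
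Suppose that for some $C$ and all large $|\xi|$,
\begin{equation}\label{class}
|\xi|^{(d+2)/4}/g(|\xi|)\leq m(\xi)\leq C|\xi|^{(d+2)/4}.
\end{equation}
Then \eqref{ns} has a global smooth solution for every smooth, compactly supported, divergence-free $u_0$.
\end{theorem}

For example, one may take
$$m(\xi)=\frac{|\xi|^{(d+2)/4}}{\log^{1/2}(10+|\xi|)\,\big(\log\log(10+|\xi|)\big)^{\gamma}}$$
with $\gamma\leq1$, whereas \eqref{barrier} requires $\gamma\leq1/2$. The monotonicity assumptions are those of \cite{bmr}. The upper bound in \eqref{class} is not needed in \cite{tao} or \cite{bmr}. It says that the dissipation is no stronger than critical, and it is automatic for the symbols $|\xi|^{(d+2)/4}/g(|\xi|)$.

One would like to go on to $g(s)=s^\varepsilon$, or at least to arbitrary powers of the logarithm. Our second result shows that both extensions are false.

\begin{theorem}\label{blow}
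Let $d=3$. There exist $A<\infty$, an even symbol $m$ with
$$|\xi|^{5/4}/\log^A(e+|\xi|)\leq m(\xi)\leq|\xi|^{5/4}\qquad\text{for all }\xi\in\R^3,$$
and a smooth, compactly supported, divergence-free $u_0$, such that the solution to \eqref{ns} blows up.
\end{theorem}

In three dimensions, then, the threshold for global regularity lies between two powers of the logarithm, both for the class \eqref{class} and for the larger class of \cite{tao}, \cite{bmr}. The closest earlier blowup results alter the nonlinear term: it is averaged in \cite{tao-av}, and projected onto a sparse set of modes and polarisations (with hypodissipation) in \cite{miller}. Blowup for the Navier-Stokes system with a smooth external force was recently announced in \cite{openai}; we do not use that construction.

The idea behind Theorem \ref{main} is as follows. The condition \eqref{barrier} allows the energy to double its frequency in a single turnover time. But if almost no energy is left behind, then the fluid that is left behind has almost no vorticity. Since the flow preserves volume, the vorticity of this fluid must have been reduced by a power of $g$, and that takes $\log g$ turnover times. We make this precise with a logarithmic functional of the mollified vorticity, in the spirit of the transport estimates of DiPerna-Lions \cite{dl} and Crippa-De Lellis \cite{cdl}. A qualitative relative of this argument is the theorem of Chae and Wolf \cite{cw} that a Type I Euler singularity carries no atom of energy.

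For Theorem \ref{blow} we lower the critical symbol on a sequence of small balls, so that only a prescribed network of frequency interactions survives. Most of the energy sits in a velocity component which is advected like a passive scalar. Each time it moves to a higher frequency, a small fraction of it is diverted to drive the next move, which takes place after a delay. The plan of building a self-replicating circuit from amplifiers, rotors and delayed abrupt transitions comes from \cite{tao-av}. The new point is to realise such a circuit inside the true nonlinearity by choosing only a scalar damping.

\begin{remark}
The two theorems do not meet. The exponent $A$ given by the proof is large, and we do not know whether every $A>1/2$ is admissible. The symbol in Theorem \ref{blow} is neither radial nor continuous, so the theorem says nothing about the pure powers $m(\xi)=|\xi|^\alpha$ with $\alpha<5/4$.
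\end{remark}

\section{Proof of the regularity theorem}

In this section we prove Theorem \ref{main}. Write $\beta:=(d+2)/2\geq5/2$. Implied constants may depend on $d,m,g,u_0$, and unlabelled norms are in $L^2$. Let $P_{\leq N}$, $P_{>N}$ be the sharp Fourier projections, and set
$$e(N):=\sup_{0\leq t<T_*}\|P_{>N}u(t)\|.$$
This is non-increasing in $N$, and at most $\|u_0\|$ by the energy identity. We have
\begin{equation}\label{flux}
\partial_t\|P_{>N}u\|^2+2\|DP_{>N}u\|^2=\Pi_N:=-2\int P_{>N}u\cdot(u\cdot\nabla)P_{\leq N}u\ dx.
\end{equation}
In any non-zero contribution to $\Pi_N$, one of the last two factors has frequency above $N/2$. Hence
\begin{equation}\label{fluxb}
|\Pi_N|\lesssim N\|\widehat{P_{\leq N}u}\|_{L^1}\|P_{>N/2}u\|^2\lesssim N^\beta.
\end{equation}

By \cite{tao} we may assume that $g$ is unbounded. Let $I_k$ be the interval $\{s\geq1:2^{k-1}<g(s)^2\leq2^k\}$. We always take $k$ large, put $G:=2^k$, and write $X\lessapprox Y$ for $X\lesssim k^{O(1)}Y$. The hypotheses give
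\begin{equation}\label{lower}
m(\xi)^2\geq\min(|\xi|,N')^\beta/G\qquad\text{if }[N,N']\subset I_k\text{ and }|\xi|\geq N.
\end{equation}

\begin{proposition}\label{drop}
If $[N/G^2,NG^2]\subset I_k$ and $e(NG^2)>k^{-6}$, then
$$e(N/G^2)-e(NG^2)\gtrsim k^2/G.$$
\end{proposition}

\begin{proof}
Let $t_1$ be any time at which $e:=\|P_{>NG^2}u(t_1)\|\geq k^{-6}$, and put
$$\Delta:=e(N/G^2)^2-e^2+G^{-3}.$$
It is enough to show that $\Delta\gtrsim ek^2/G$, so we may assume $\Delta\leq ek^2/G$. Replace $u$ by $N^{-d/2}u(t/N^\beta,x/N)$ and $m$ by $N^{-\beta/2}m(N\xi)$. This preserves $L^2$ norms, the form of \eqref{lower}, and the bound $m\lesssim(1+|\xi|)^{\beta/2}$, and it moves the frequency $N$ to $1$. Since $N\geq G^2$, we now have $\|P_{>1}u(0)\|\lesssim G^{-2}$.

\emph{Step 1: a short time interval.} Let $t_0$ be the last time before $t_1$ at which $\|P_{>1}u\|=e/2$. All time integrals in this proof are over $[t_0,t_1]$. From \eqref{flux} and \eqref{fluxb} we get $t_1-t_0\gtrsim e^2$, and from the energy identity and \eqref{lower} we get $t_1-t_0\lessapprox G$. The total flux through the frequency $G^{-2}$ is therefore at most $G^{-3}$, and \eqref{flux} yields
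\begin{equation}\label{small}
\|P_{\leq G^2}P_{>G^{-2}}u(t_1)\|^2+2\int\|DP_{>G^{-2}}u\|^2\,dt\leq\Delta.
\end{equation}
Using \eqref{lower} again, we improve the upper bound to $t_1-t_0\lessapprox1$, and obtain
\begin{equation}\label{aint}
\int a(t)\,dt\lesssim G\Delta\lessapprox1,\qquad\text{where }a(t):=\int_{\R^d}\min(|\xi|,G^2)^\beta|\hat u(t,\xi)|^2\,d\xi.
\end{equation}

\emph{Step 2: the mollified vorticity.} Set $K:=G^{1/(1000d)}$ and $M:=K^{48}$, so that $M^{\beta+1}\leq G^{1/10}$. Let $S$ be a standard smooth cutoff to frequencies $|\xi|\leq2M$, with symbol $1$ on $|\xi|\leq M$ and kernel $\varphi$. Put $v:=Su$ and $\omega:=\curl v=(\partial_iv_j-\partial_jv_i)_{i,j}$. Then
\begin{equation}\label{vort}
(\partial_t+v\cdot\nabla)\omega=O(|\nabla v||\omega|)-R_1-R_2,
\end{equation}
where $R_1:=\curl\nabla\cdot r(u,u)$, $R_2:=D^2\omega$, and $r(u_1,u_2):=S(u_1\otimes u_2)-Su_1\otimes Su_2$. As in \cite{cet}, we write $r(u_1,u_2)(x)$ as
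$$\frac12\iint\varphi(y)\varphi(z)\,(u_1(x-y)-u_1(x-z))\otimes(u_2(x-y)-u_2(x-z))\,dy\,dz.$$
This shows that $\|r(u_1,u_2)\|_{L^1}\lesssim M^{-2}\|u_1\|_*\|u_2\|_*$, where $\|u\|_*:=\|\min(|\xi|,M)\hat u\|$. Also, $r(u_1,u_2)$ has frequencies $O(M)$, and it vanishes if both arguments have frequencies at most $\sqrt M$. By Bernstein's inequality and $\beta\geq5/2$,
$$\|R_1\|_{L^1}\lesssim\|u\|_*\|P_{>\sqrt M}u\|_*\lesssim M^{-1/8}(1+a).$$
The upper bound on $m$ gives $\|R_2\|\lesssim M^{1+\beta/2}\|DP_{>G^{-2}}u\|+G^{-2}$. So by \eqref{small} and \eqref{aint},
\begin{equation}\label{errors}
\int\|R_1\|_{L^1}\,dt\lessapprox K^{-6},\qquad\int\|R_2\|\,dt\leq G^{-1/3}.
\end{equation}

Let $q:=4d/(d+2)\in(2,4)$, so that $\|\nabla v\|_{L^q}\lesssim a^{1/2}$ by Sobolev embedding. Define
$$Z(t):=\Big(K^{-q}+\int_{\R^d}\log_+^q(K|\omega|)\,dx\Big)^{1/q}.$$
Since $\|\omega\|_{L^\infty}\lesssim M^\beta$ and $\|\omega\|\lesssim M$, the logarithm is $O(k)$ and is non-zero on a set of measure $O(K^2M^2)$. As $v$ is divergence-free, \eqref{vort} and H\"older's inequality give
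\begin{equation}\label{logz}
|\partial_t\log Z|\lesssim a^{1/2}/Z+k^3K^5\big(\|R_1\|_{L^1}+KM\|R_2\|\big).
\end{equation}
By \eqref{errors}, the last term has time integral $o(1)$ as $k\to\infty$. By \eqref{small} we have $\|\omega(t_1)\|_{L^\infty}\lesssim M^\beta\Delta^{1/2}+G^{-2\beta}=o(1/K)$, and so $Z(t_1)=1/K$.

\emph{Step 3: a lower bound for $Z$.} Let $B$ be the set of $t\in[t_0,t_1]$ with $\|P_{>K}u\|>e/10$. Then $|B|\lessapprox K^{-\beta}$ by \eqref{aint}. We claim that
\begin{equation}\label{fk}
Z\,a^{1/2}\gtrsim ek\qquad\text{on }[t_0,t_1]\setminus B.
\end{equation}
Let $P$ be a smooth Littlewood-Paley cutoff to $1/2\leq|\xi|\leq2K$ with symbol $1$ on $1\leq|\xi|\leq K$, and put $\phi:=|\nabla|^{-2}P^2\omega$. Then $\langle\omega,\phi\rangle=2\|Pu\|^2$ and $\|\nabla\phi\|\lesssim\|Pu\|$. Outside $B$ we have $\|Pu\|\gtrsim e$. Moreover
$$\partial_t\phi=-|\nabla|^{-2}P^2\curl\nabla\cdot(u\otimes u)-|\nabla|^{-2}P^2R_2.$$
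The operator acting on $u\otimes u$ is a sum of $O(k)$ dyadic pieces of order zero, so its norm on $L^1$ is $O(k)$. Integrating back from $t_1$ and using \eqref{small}, \eqref{errors}, we can write $\phi=\phi_1+\phi_2$ with $\|\phi_1\|_{L^1}\lessapprox1$ and $\|\phi_2\|\lesssim G^{-1/3}$.

Let $\Omega:=\{|\omega|>K^{-1/2}\}$. The contribution of the complement of $\Omega$ to $\langle\omega,\phi\rangle$ is $\lessapprox K^{-1/2}+MG^{-1/3}$, hence $o(e^2)$. Outside $B$, the H\"older and Sobolev inequalities therefore give
$$\|Pu\|^2\lesssim\|\omega\|_{L^{q/2}(\Omega)}\|\phi\|_{L^{2d/(d-2)}}\lesssim|\Omega|^{1/q}a^{1/2}\|Pu\|.$$
Since $Z\gtrsim k|\Omega|^{1/q}$, this proves \eqref{fk}.

Because $t_1-t_0\gtrsim e^2$, there is a time $t\in[t_0,t_1]\setminus B$ with $a(t)\lessapprox1$, and then $Z(t)\gtrapprox1$. Integrate \eqref{logz} from $t$ to $t_1$. On $B$ we use $Z\geq1/K$ and Cauchy-Schwarz, which gives a contribution $\lessapprox K^{1-\beta/2}$. Elsewhere we use \eqref{fk}. We conclude that
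$$k\lesssim\log\frac{Z(t)}{Z(t_1)}\lesssim1+\frac1{ek}\int a\,dt\lesssim1+\frac{G\Delta}{ek},$$
which is the required bound on $\Delta$.
\end{proof}

Let $L_k:=\int_{I_k}ds/s$, and call $k$ \emph{long} if $L_k\geq G/k^3$. By \eqref{cond} the series $\sum_k kL_k/2^k$ diverges, and it still diverges when restricted to long $k$. For long $k$, let $N_k$ be the logarithmic midpoint of $I_k$. The lower half of $I_k$ contains $\gtrsim L_k/k$ disjoint intervals $[N/G^2,NG^2]$. So if $e(N_k)>k^{-6}$, Proposition \ref{drop} shows that $e(\cdot)$ decreases by $\gtrsim kL_k/2^k$ across $I_k$. As $e(\cdot)$ is bounded, there are arbitrarily large long $k$ with
$$e(N_k)\leq k^{-6}.$$

Fix such a $k$. The rest of the proof is a version of the flux argument of \cite{bmr}. Put
$$E(N):=\sup_{t<T_*}\Big(\|P_{>N}u(t)\|^2+2\int_0^t\|DP_{>N}u\|^2\,dt'\Big)\leq\|u_0\|^2$$
and $J:=\lceil G/k^5\rceil$. Suppose that $N\geq G^2N_k$ and $2^JN\in I_k$. For $N'\geq N$, the bound \eqref{fluxb} gives $|\Pi_{N'}|\lesssim k^{-6}(N')^\beta\|P_{>N'/2}u\|^2$. By \eqref{lower}, the sum of these quantities over $N'=2N,4N,\dots,2^JN$ is $O(k^{-6}G\|DP_{>N}u\|^2)$. Integrating \eqref{flux} in time and averaging over these $N'$, we obtain
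$$E(2^JN)\leq\|P_{>N}u_0\|^2+O(1/k)E(N)\leq G^{-4}+\tfrac1{16}E(N).$$
Since $kJ=o(L_k)$, we can iterate this $k$ times inside $I_k$. This produces $N_*\in I_k$ with $N_*\geq G^2$ and $e(N_*/G^2)\lesssim G^{-2}$.

Let $s:=d+2$. The standard commutator estimate and \eqref{lower} give
$$\partial_t\|u\|_{\dot H^s}^2\leq C\|\nabla u\|_{L^\infty}\|u\|_{\dot H^s}^2-2G^{-1}N_*^\beta\|P_{>N_*}u\|_{\dot H^s}^2.$$
At all times, $\|P_{\leq N_*}u\|_{\dot H^s}\lesssim G^{-2}N_*^s$ and $\|\nabla P_{\leq N_*}u\|_{L^\infty}\lesssim G^{-2}N_*^\beta$. Hence whenever $\|u\|_{\dot H^s}=G^{-3/2}N_*^s$, we have $\|\nabla u\|_{L^\infty}\lesssim G^{-3/2}N_*^\beta$, and the right-hand side is negative. For large $k$ the norm $\|u\|_{\dot H^s}$ starts below this level, so it remains bounded and $T_*=\infty$. This proves Theorem \ref{main}.

\section{Proof of the blowup theorem}

We turn to Theorem \ref{blow}, and discard the notation of the previous section. We work with odd solutions $u(t,x)=i\int_{\R^3}e^{ix\cdot\xi}f(t,\xi)\,d\xi$, where $f$ is real, odd and orthogonal to $\xi$. If $\pi_\xi$ is the orthogonal projection onto $\xi^\perp$, then \eqref{ns} reads
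\begin{equation}\label{feq}
\partial_tf+m^2f=Q,\qquad Q(\xi):=\pi_\xi\int(\xi\cdot f(\xi'))f(\xi-\xi')\,d\xi'.
\end{equation}
We write $\tilde F(\theta):=F(-\theta)$, and $\|\cdot\|_p$ for the $L^p$ norm.

\subsection{The frequencies}

Let $\mathsf T(\xi_1,\xi_2,\xi_3):=\sqrt2(\xi_1,-\xi_3,\xi_2)$ and $N_n:=2^{n/2}$. Given $h>0$, the \emph{carriers of level $n$} are
\begin{gather*}
x_n:=\mathsf T^n(1,h,0),\qquad v_n:=\mathsf T^n(-3,h,0),\qquad y_n:=\mathsf T^n(2\sqrt2,0,0),\\
w_n:=y_n+v_n,\qquad s_n:=x_n-w_{n-1},\qquad z_n:=s_n-w_{n-1}
\end{gather*}
and their negatives. They satisfy
\begin{align}
y_n+v_n&=w_n,& x_n+v_n&=-x_{n+2},& x_n-v_n&=y_{n+1},\label{gate}\\
x_n-w_{n-1}&=s_n,& s_n-w_{n-1}&=z_n,& z_n-x_{n+1}&=w_n.\label{wire}
\end{align}
We call the triads \eqref{gate} the \emph{$n$-th gate}. They lie in the plane with unit normal $e_n:=\mathsf T^n(0,0,1)/N_n$. In the solution we construct, the triads \eqref{wire} place a tiny seed at $w_n$. The wave at $y_n$ is unstable, being the middle wavenumber of a planar triad \cite{fj}, and after a delay it passes to $w_n$ while emitting a pulse at $v_n$. This pulse carries the wave at $x_n$ to $x_{n+2}$, and loads $y_{n+1}$.

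\begin{lemma}\label{res}
The carriers are distinct and non-zero. Up to sign and rearrangement, the only relations $k_1+k_2=k_3$ among them are \eqref{gate}, \eqref{wire} and $y_n+y_n=y_{n+2}$.
\end{lemma}

\begin{proof}
The carriers with $\xi_2=h$ are the following.
{\small$$\begin{array}{c|ccccccc}
&x_0&v_0&w_0&s_0&z_0&z_{-1}&-s_1\\\hline
\xi_1&1&-3&2\sqrt2-3&\frac3{\sqrt2}-1&3\sqrt2-3&3-\frac3{\sqrt2}&\sqrt2-3\\
\sqrt2\xi_3/h&0&0&0&1&2&-1&-2
\end{array}$$}%
All carriers with $\xi_2\neq0$ arise from these by a sign and a power of $-\mathsf T^2=\operatorname{diag}(-2,2,2)$. The carriers with $\xi_2=0$ are the $\pm y_n$ and those with $(\xi_1,\sqrt2\xi_3/h)=\pm(-(-2)^jc/\sqrt2,2^j)$, where $j\in\Z$ and $c\in\{1,-3,2\sqrt2-3\}$. Distinctness follows, and relations among the $\pm y_n$ alone are clear.

After applying a power of $\mathsf T$ and rearranging, any other relation has second coordinates $h-h=0$ or $h+h=2h$. Now compare the third coordinates, and the rational and irrational parts of the first. The differences of two columns that are carriers are, up to sign, $x_0-v_0$, $w_0-v_0$, $s_0-x_0$, $x_0-z_{-1}$, $z_0-s_0$, $z_0-w_0$ and $w_0+s_1$. The sums that are carriers are $x_0+v_0$ and $w_0-s_1$. Each is an instance of \eqref{gate} or \eqref{wire}.
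\end{proof}

For $k_1+k_2=k_3$ and vector-valued functions $F_1\perp k_1$, $F_2\perp k_2$, put
$$B(F_1,F_2):=\pi_{k_3}\big((k_2\cdot F_1)*F_2+(k_1\cdot F_2)*F_1\big).$$
This vanishes for collinear triads. If the $k_j$ are orthogonal to a unit vector $e$, split $F_j=\mathsf t_j\,e\times k_j/|k_j|+\mathsf n_je$ into \emph{tangential} and \emph{normal} components. With $\Delta:=e\cdot(k_1\times k_2)$, the tangential and normal components of $B(F_1,F_2)$ are
\begin{equation}\label{planar}
\frac{\Delta(|k_2|^2-|k_1|^2)}{|k_1||k_2||k_3|}\,\mathsf t_1*\mathsf t_2\qquad\text{and}\qquad\Delta\Big(\frac{\mathsf t_1*\mathsf n_2}{|k_1|}-\frac{\mathsf t_2*\mathsf n_1}{|k_2|}\Big).
\end{equation}
For the triads \eqref{gate} this will produce the constants
\begin{gather*}
a_0:=\frac{4h}{|v_0|},\qquad\alpha_1:=\frac4{1+h^2},\qquad\alpha_2:=\frac{3h^2-5}{2+2h^2},\\
(a_1,a_2,a_3):=\frac{2\sqrt2h}{|y_0||v_0||w_0|}\big(|y_0|^2-|w_0|^2,\ |v_0|^2-|y_0|^2,\ |v_0|^2-|w_0|^2\big).
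\end{gather*}

One more constant comes from \eqref{wire}. Regard $B$ as acting on vectors, with products in place of convolutions. Start with $e_0$ at $x_0$, apply $B$ twice against the unit tangential vector at $-w_{-1}$ (for the normal $e_{-1}$), and then once against $-e_1$ at $-x_1$. Let $a_4$ be the tangential component of the resulting vector at $w_0$.

We claim that $a_4\neq0$ for all but finitely many $h$. Up to normalising factors it is rational in $h$, so it suffices to let $h\to0$. Write $-w_{-1}=(c,0,h/\sqrt2)$ with $c=3/\sqrt2-2\in(0,1)$, and use the tangential vector $(h/\sqrt2,0,-c)$. The first two steps multiply a vector $e_0+O(h)$ by $\frac h{\sqrt2}(1-\frac c{1+jc})$, $j=0,1$, to leading order. So at $z_0$ we have a non-zero multiple of a vector $U=e_0+O(h)$, and $U\perp z_0$ forces $U_1=-\sqrt2h/(1+2c)+O(h^2)$. Before projection, the last step gives $\pm(hU+(U\cdot w_0)(0,1,0))$. Its inner product with $e_0\times w_0$ is $\pm(2\sqrt2-3)^2U_1+O(h^2)\neq0$, as claimed.

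At $h=\sqrt7$ we have $a_1,a_2,a_3>0$, $\alpha_1=1/2$ and $\alpha_2=1$. We may therefore fix $h$ near $\sqrt7$ so that $a_1,a_2,a_3>0$, $a_4\neq0$, and
\begin{equation}\label{contract}
\sqrt{\alpha_1/\alpha_2}\,\sinh\big(\tfrac\pi2\sqrt{\alpha_1\alpha_2}\big)<0.96,\qquad\cosh\big(\tfrac\pi2\sqrt{\alpha_1\alpha_2}\big)<2.
\end{equation}

\subsection{The symbol and the datum}

Choose $1\ll A_0\ll A_1\ll A_2\ll A_3\ll A_4\ll n_0$, each sufficiently large in terms of its predecessors. The exponents in $n^{O(1)}$ are always absolute. Other implied constants may depend on the $A_i$, but not on $n$ or $n_0$. The symbols $\tO$ and $\lessapprox$ allow an extra factor of $\log^{O(1)}n$. For $n\geq n_0$ we set, often omitting the subscript $n$,
\begin{gather*}
\sigma:=n^{-A_1},\qquad\ell:=n^{A_2},\qquad\rho_n:=n^{-A_4}N_n,\qquad\eta:=|B(0,1/n)|^{1/2}\sim n^{-3/2},\\
r_n:=N_n\rho_n^{3/2},\qquad\lambda_n:=\eta^4r_n/\ell,\qquad\varepsilon:=\sigma^2\eta^{-4}/\ell,\qquad\zeta:=n^{-1.8},\qquad\zeta_0:=n^{-1.9}.
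\end{gather*}
Fix a smooth radial $\psi:\R^3\to[0,1]$ which equals $1$ on $B(0,1/2)$ and is positive exactly on the open unit ball. Let $\psi_n:=\psi(\cdot/L_n)$, where $L_n$ is determined by
\begin{equation}\label{tune}
a_2a_3\eta^2\|\psi_n\|_2^2=\gamma^2,\qquad\gamma:=a_0|B(0,1)|^{1/2}|B(0,\rho_{n+2}/\rho_n)|^{1/2}.
\end{equation}
Note that $L_n/n$ tends to a positive limit.

We keep the carriers of level $n\geq n_0$, except $\pm s_{n_0}$ and $\pm z_{n_0}$. The \emph{band} of a carrier is the ball around it of radius $\rho_n$ for $\pm x_n$, of radius $\rho_n/n$ for $\pm y_n$, and of radius $2L_n\rho_n$ otherwise. The bands are disjoint. When working at level $n$, we describe $f$ on the band of a carrier $k$ of level $n+O(1)$ by its \emph{envelope}
$$F_k(\theta):=\rho_n^{3/2}\pi_kf(k+\rho_n\theta),$$
extended by zero. We also divide the carriers by $N_n$ in the definition of $B$, and use the time $\tau:=\lambda_nt$, with a dot for $\partial_\tau$. Changing $n$ by $O(1)$ rescales $\theta$ and $\tau$ by bounded factors and preserves $\|F_k\|_2$. We have $F_{-k}=-\tilde F_k$. Let $\phi_n$ be the $L^2$-normalised indicator function of the band of $x_n$, in the variable $\theta$.

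Relative to $e_n$, let $X_n$ be the normal component of $F_{x_n}$, and let $Y_n,W_n,V_n$ be the tangential components of $F_{y_n}$, $F_{w_n}$, $\ell\eta^{-4}F_{v_n}$. The remaining components are denoted $X_n',Y_n',W_n',V_n'$, and will be errors. Since $e_{n+1}\times(1,0,0)=e_n=-e_{n+2}$, the components of $F_{y_{n+1}}$ and $F_{x_{n+2}}$ along $e_n$ are $Y_{n+1}$ and $-X_{n+2}$.

The symbol depends on a sequence $\delta=(\delta_n)_{n\geq n_0}$ of measurable functions on $B(0,2L_n)$ with $|\delta_n|\leq\zeta$. Their purpose is to stop errors in the shape of $W_n$ from accumulating. Put
$$\Gamma_n:=\eta^2\,\psi_n*(\psi_n+2\tilde\delta_n),\qquad\mu_n(\theta):=n^{-2}+\frac{\psi_n(\theta)}{\Gamma_{n-1}(\rho_n\theta/\rho_{n-1})},$$
where the quotient is zero outside the support of $\psi_n$. On that support the denominator is comparable to $1$, because $L_n\rho_n/(L_{n-1}\rho_{n-1})\to\sqrt2<2$. Also $|\nabla^j\Gamma_n|\lesssim n^{-j}$ for $j\leq2$. Define the even symbol $m$ by
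$$m(\xi)^2:=\begin{cases}
n^{-10}\lambda_n&\text{on the bands of }x_n,y_n,w_n,\\
\ell r_n&\text{on the band of }v_n,\\
\ell r_n/\sigma&\text{on the band of }s_n,\\
\ell r_n/(\sigma\mu_n(\theta))&\text{at }\xi=z_n+\rho_n\theta\text{ in the band of }z_n,\\
|\xi|^{5/2}&\text{outside all bands.}
\end{cases}$$
The bands in the first line are called \emph{slow} and the others \emph{fast}. Since $r_n=n^{-3A_4/2}N_n^{5/2}$, the bounds in Theorem \ref{blow} hold with $A=A_4$.

Let $\langle j\rangle:=\max(j,n_0)$. Let $\Omega_j:=\{N_j\leq|\xi|<N_{j+1}\}$ for $j\geq1$, and $\Omega_0:=B(0,N_1)$. Write $f^{\rm off}$ for the part of $f$ outside the bands. We choose $u_0$, independently of $\delta$, so that at time zero
\begin{equation}\label{data}
X_{n_0}=\phi_{n_0},\qquad X_{n_0+1}=\phi_{n_0+1},\qquad Y_{n_0}=1,\qquad W_{n_0}=\eta^2\varepsilon\psi_{n_0}
\end{equation}
on the respective bands and all other components vanish, up to uniform errors $n^{-A_3}$ at level $n$. We also require that $\|f\|_2\leq3$, that $\|f^{\rm off}\|_{L^2(\Omega_j)}\leq\frac12\langle j\rangle^{-A_3}$, and that $\rho_n^{3/2}|f|\lesssim1$ for $|\xi|\sim N_n$. To arrange this, project the prescribed fields by $\pi_\xi$, cut them off smoothly in a very thin layer outside the bands, and extend them to be odd. This gives the curl of an even Schwartz field. Then cut that field off smoothly and radially at a very large radius in physical space.

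\emph{Assume for contradiction that the solution is global for every $\delta$.} We use this to select $\delta$. Let $M_n(t):=\sup_{t'\leq t}\|W_n(t')\|_2$, let $\varpi_n$ be a continuous probability density supported in $[n^{-5},n^{-4}]$, and put
\begin{equation}\label{read}
R_n:=\int_{t=0}^1\varpi_n(M_n)\frac{\langle W_n,\psi_n\rangle}{M_n^2}\,W_n\ dM_n(t).
\end{equation}
Let $\Phi(\delta)_n$ be $R_n-\psi_n$, truncated pointwise to $[-\zeta,\zeta]$. The set of all $\delta$ is convex, and it is compact and metrisable in the product of the weak $L^2$ topologies. If $\delta^{(i)}\to\delta$, then the symbols converge pointwise, and
$$\partial_t\|u^{(i)}-u\|_2\leq\|\nabla u\|_\infty\|u^{(i)}-u\|_2+\|((D^{(i)})^2-D^2)u\|_2.$$
By dominated convergence, $u^{(i)}\to u$ in $C([0,1];L^2)$. Hence the measures $dM_n$ converge weakly and each $R_n$ converges in $L^2$. So $\Phi$ is continuous, and has a fixed point by the Schauder-Tychonoff theorem. From now on $\delta$ is this fixed point.

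For $n\geq n_0$, let $t_n$ be the first time in $[0,1]$ at which one of $F_{w_j},F_{y_{j+1}},F_{x_{j+2}}$ has $L^2$ norm $j^{-A_0}$ for some $j\geq n$. Put $t_n:=\infty$ if there is no such time, and $t_n:=0$ for $n<n_0$. The $t_n$ are non-decreasing, and since $u$ is smooth they are eventually infinite. Let $T_n:=\lambda_n^{-1}\log^2n$, let $n_*\geq n_0$ be the least index with
\begin{equation}\label{stall}
t_{n_*}>t_*:=t_{n_*-1}+T_{n_*},
\end{equation}
and restrict attention to $t\leq t_*$. As $T_n$ decays geometrically, we have $t_*<1$, and $[t_{n-1},t_*]$ has length $O(T_n)$ for all $n\geq n_0$. (Intervals whose endpoints are in the wrong order are empty.) We will show that \eqref{stall} is impossible.

\subsection{The envelope equations}

Let $K$ be a large integer depending only on $A_3$. For $j\geq0$, let $i(j)$ be the least $i$ with $N_i\geq\langle j\rangle^{0.8A_4}N_j$, and let $E_j:=[t_{i(j)-K},t_*]$. Since $T_n\leq n^{1.6A_4}N_n^{-5/2}$, we have
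\begin{equation}\label{late}
N_j^{5/2}|E_j|\leq\langle j\rangle^{-A_4/3}.
\end{equation}

\begin{lemma}\label{env}
The following hold on $[0,t_*]$.
\begin{itemize}
\item[(a)] $\|f^{\rm off}\|_{L^2(\Omega_j)}\leq\langle j\rangle^{-A_3}$ for all $j\geq0$.
\item[(b)] If $k$ has level $n\geq n_0+K$ and $t\leq t_{n-K}$, then $\|F_k\|_\infty\leq n^{-0.8A_3}$.
\item[(c)] If $k$ has level $n$, then on its band
\begin{equation}\label{enveq}
r_n^{-1}(\partial_t+m^2)F_k=\sum_{k_1+k_2=k}B(F_{k_1},F_{k_2})+O(n^{-0.9A_3}+1_{E_n}(t)),
\end{equation}
the sum being over the unordered pairs given by \eqref{gate}, \eqref{wire}.
\end{itemize}
\end{lemma}

\begin{proof}
Since $f$ decays rapidly in $\xi$, uniformly on $[0,1]$, we can use a continuity argument. We assume (a) and (b) up to some time, deduce (c), and then improve (a) and (b).

The energy bound gives $|Q(\xi)|\lesssim|\xi|$. Dividing by the damping, we get $\rho_n^{3/2}|f|\lesssim\ell n^{16}$ for $|\xi|\sim N_n$, and
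\begin{equation}\label{fast}
\|F_k\|_\infty\lesssim r_n/\inf m^2\qquad\text{on each fast band.}
\end{equation}
Now consider $r_n^{-1}\rho_n^{3/2}Q$ on a band of level $n$, and let $C$ be a large constant. By (a) and the smallness of the bands, $\|f\|_{L^1(B(0,Cn\rho_n))}\lesssim(n\rho_n)^{3/2}n^{-A_3}$. So interactions in which one frequency is at most $Cn\rho_n$ contribute $O(\ell n^{18-A_3})$. The other interactions involving $f^{\rm off}$ contribute $O(n^{1-A_3})$, by Cauchy-Schwarz.

It remains to consider three interacting bands. The two highest levels differ by $O(1)$. If the corresponding carriers do not cancel, then all three levels differ by $O(1)$. There are finitely many such configurations up to $\mathsf T$, so the carriers satisfy one of the relations in Lemma \ref{res}. Replacing frequencies by carriers then costs $O(n^{1-A_4})$, and gives the sum in \eqref{enveq}. If the two carriers do cancel, then either one input frequency is at most $Cn\rho_n$, or both inputs have level at least $i(n)$. By (b), the latter case contributes $O(n^{4-1.6A_3}+1_{E_n})$. This proves (c).

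Next we improve (a). The growth during $E_j$ is acceptable by \eqref{late}, so let $0<t\leq t_{i(j)-K}$. Split $f=f_1+f_2$, where $f_1$ consists of the bands of level below $i(j)$. Then $\|f_1\|_1\lesssim N_j^{3/2}\langle j\rangle^{-A_4/4}$, while $\|f_2\|_{L^2(\Omega_l)}\lesssim\langle l\rangle^{2-0.8A_3}$ for all $l$. By Young's inequality,
\begin{align*}
N_j^{-1}\|Q\|_{L^2(\Omega_j)}&\lesssim\|f_1\|_1+\big(\|f_2\|_{L^1(|\xi|\leq N_j)}+N_j^{3/2}\|f_2\|_{L^2(|\xi|\geq N_j)}\big)\|f_2\|_{L^2(|\xi|\geq N_j/2)}\\
&\lesssim N_j^{3/2}\langle j\rangle^{5-1.6A_3}.
\end{align*}
Since $m^2\geq N_j^{5/2}$ on $\Omega_j$ outside the bands, this improves (a).

Finally, let $t\leq t_{n-K}$. Let $S_l$ be the supremum, over these times and over levels within $l$ of $n$, of $\|F_k\|_2$ for slow bands and $\ell\|F_k\|_2$ for fast bands. The definition of $t_{n-K}$, together with \eqref{fast} and \eqref{enveq}, gives $S_{K-5}\lesssim n^{-A_0}$. Every triad in \eqref{enveq} contains a fast band, and its levels differ by at most $2$. Dividing by the damping, we get
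$$S_l\leq n^{O(1)}\big(S_{l+2}^2+\ell n^{-0.9A_3}\big)\qquad(l\leq K-7),$$
and the same bound holds with $L^\infty$ norms on the left. If $K$ is large, iterating this improves (b).
\end{proof}

We now eliminate the fast bands. Work at level $n$ on an interval $[t_{n-O(1)},t_*]$, which has length $\tO(1)$ in $\tau$. Call a term \emph{negligible} if its norm in $L^1_\tau L^\infty_\theta$ is at most $n^{O(1)}\ell^{-2}$; this is far smaller than $\varepsilon$. By \eqref{late}, \eqref{enveq} and \eqref{fast}, the slow envelopes have total variation $n^{O(1)}$ in $L^2$.

A fast envelope relaxes at a rate $m^2/\lambda_n\geq\ell^2$ in $\tau$, and this rate varies by a factor $O(n^2)$ over its band. Suppose that the right side of \eqref{enveq} is $H+H'$, where $H$ has size and total variation $n^{O(1)}$ in $L^\infty$. Then Duhamel's formula gives
$$\|F_k-r_nm^{-2}H\|_{L^1_\tau L^\infty_\theta}\leq n^{O(1)}\ell^{-1}\big(\ell^{-2}+\|H'\|_{L^1_\tau L^\infty_\theta}\big).$$
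We apply this with $H$ equal to the sum of the products of two slow envelopes. The bands $s_n$ and $z_n$ also force each other, so for these we substitute the result back and apply the estimate once more. This determines every fast envelope up to $n^{O(1)}\ell^{-3}$.

In what follows we omit negligible terms, and restrict each right-hand side to the band in question. We write $\bigO(F*F')$ for a bounded multiple of $F*F'$, possibly with reflected factors. By \eqref{planar},
\begin{align}
\eta^4V_n&=a_1\tilde Y_n*W_n+\bigO(X_n'*X_{n+2}')+\bigO(X_n'*Y_{n+1}'),\label{V}\\
\eta^4V_n'&=\mathcal A_n(Y_n',W_n')+H_n,\label{Vp}
\end{align}
where $\mathcal A_n(Y',W')=\bigO(W_n*Y')+\bigO(Y_n*W')$ and
$$H_n=\bigO(X_n'*X_{n+2})+\bigO(X_n*X_{n+2}')+\bigO(X_n'*Y_{n+1})+\bigO(X_n*Y_{n+1}').$$
The derivative of a slow envelope is the sum of its damping, which has rate $O(n^{-10})$, the contributions of the gates, and those of the triads \eqref{wire}. The contributions of the $n$-th gate, indicated by arrows, are
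\begin{equation}\label{sys}
\begin{aligned}
\dot W_n&\leftarrow a_2Y_n*V_n,\qquad\qquad\dot Y_n\leftarrow-a_3\tilde V_n*W_n,\\
\dot X_{n+2}&\leftarrow-a_0\tilde V_n*\tilde X_n+\bigO(V_n'*X_n'),\\
\dot Y_{n+1}&\leftarrow a_0\tilde V_n*X_n+\bigO(V_n'*X_n'),\\
\dot X_n&\leftarrow a_0\tilde V_n*\tilde X_{n+2}-a_0V_n*Y_{n+1}+\bigO(V_n'*X_{n+2}')+\bigO(V_n'*Y_{n+1}'),\\
\dot X_{n+2}'&\leftarrow\pm\alpha_1a_0\tilde V_n*\tilde X_n',\qquad\dot Y_{n+1}'\leftarrow\bigO(V_n*X_n'),\\
\dot X_n'&\leftarrow\pm\alpha_2a_0\tilde V_n*\tilde X_{n+2}'+\bigO(V_n*Y_{n+1}'),\\
(\dot Y_n',\dot W_n')&\leftarrow\mathcal S_n(Y_n',W_n')-\mathcal A_n^*V_n'.
\end{aligned}
\end{equation}
Here $\mathcal S_n(Y',W')=(\bigO(V_n*W'),\bigO(V_n*Y'))$ is skew-adjoint. The form of the last line expresses that a planar triad conserves the energy of its normal components.

The triads \eqref{wire} contribute
\begin{equation}\label{kick}
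O\big(n^{O(1)}(\sigma\|F_{x_{n+1}}\|_2\|F_{w_n}\|_2+\varepsilon)\big)
\end{equation}
to $\dot F_{x_{n+1}}$ and $\dot F_{w_n}$, and nothing to $\dot F_{y_n}$. In $\dot F_{w_n}$, the only such term without a factor of $F_{w_n}$ is the one that runs through all three triads in \eqref{wire}. The part of its tangential component without primed factors is $\eta^2\varepsilon\Sigma_n$, where
\begin{equation}\label{seed}
\Sigma_n:=a_4\eta^{-2}\tilde X_{n+1}*\big(\mu_n\cdot(X_n*\tilde W_{n-1}*\tilde W_{n-1})\big)\quad(n>n_0),\qquad\Sigma_{n_0}:=0.
\end{equation}

\subsection{The cascade}

Put $\chi:=\sigma^{1/2}$. Let $t_\dagger\in(0,t_*]$ be maximal such that, for all $n\geq n_0$,
\begin{equation}\label{boot}
\|X_n'\|_2\leq\chi,\qquad\|Y_n'\|_2+\|W_n'\|_2\leq n^{3.1}\chi\qquad\text{on }[0,t_\dagger].
\end{equation}
In this subsection all times are at most $t_\dagger$. At level $n$ we integrate over $J_n:=[t_{n-K},t_\dagger]$. At the start of $J_n$, the envelopes of level at least $n$ are controlled by Lemma \ref{env}(b) or by \eqref{data}. From \eqref{V} and \eqref{Vp}, up to negligible terms,
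\begin{equation}\label{crude}
\|V_n'\|_\infty\leq n^{O(1)}\chi\ \text{ on }J_n,\qquad\|V_n\|_\infty\leq n^{O(1)-A_0}\ \text{ before }t_n.
\end{equation}

Write $U:=\eta^{-2}W_n$, and let $\mathcal KU:=a_1a_2\eta^{-4}Y_n*(\tilde Y_n*U)$, with both convolutions restricted to $B(0,2L_n)$. We first check that the primed components, although they may be much larger than the seed, do not set off the gate.

\begin{lemma}\label{wait}
For $t\leq t_n$ in $J_n$ we have, up to negligible terms,
\begin{equation}\label{lin}
\dot U=\mathcal KU+\varepsilon\Sigma_n+O\Big(n^{-9}\big(\varepsilon+\sup_{\tau'\leq\tau}\|U(\tau')\|_\infty\big)\Big),
\end{equation}
the supremum being taken within $J_n$. If $t_n\leq t_\dagger$, this supremum is at least $n^{-A_0-O(1)}$ at time $t_n$.
\end{lemma}

\begin{proof}
Let $w$, $w'$ be the running suprema of $\|W_n\|_2$, $\|W_n'\|_2$. Let $Z$ be the running supremum of the $L^2$ norms of $F_{x_{j+2}},F_{y_{j+1}},F_{w_{j+1}}$ for $n\leq j\leq n+K$. All three are $O(n^{-A_0})$, and higher levels are negligible by Lemma \ref{env}(b). Up to factors $n^{O(1)}$, \eqref{V} and \eqref{Vp} bound $V_n$ by $w+\chi Z$ and $V_n'$ by $w+w'+Z$. For $j>n$, they bound $V_j$ by $n^{-A_0}Z$ and $V_j'$ by $Z$.

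In the equations for the envelopes that make up $Z$, each $V_j'$ is multiplied either by a primed component, or by $Y_j$ or $W_j$ with $j>n$. Together with \eqref{kick}, this gives
$$Z\leq n^{O(1)}(w+\varepsilon)+n^{O(1)-A_0}(Z+w').$$
In the equation for $W_n'$, the part of $-\mathcal A_n^*V_n'$ that contains $W_n'$ is dissipative. An energy estimate therefore gives $w'\leq n^{O(1)}(w+Z+\varepsilon+\sigma w')$. As $A_0$ is large, we conclude that $Z+w'\leq n^{O(1)}(w+\varepsilon)$. Inserting this into \eqref{V} and the equation for $W_n$ gives \eqref{lin}. The last claim follows because $w+w'+Z\gtrsim n^{-A_0}$ at time $t_n$.
\end{proof}

Put $p_n:=\langle X_n(t_n),\phi_n\rangle$, and $p_{n_0-2}:=p_{n_0-1}:=1$.

\begin{proposition}\label{step}
Let $n\geq n_0$. If $t_{n-1}+T_n\leq t_\dagger$, then $t_n\leq t_{n-1}+T_n$. If $t_n\leq t_\dagger$, then $1/2\leq|p_n|\leq2$, and there is a monotone function $\Theta_n$ on $J_n$, vanishing before $t_n$ and with $|\Theta_n|\leq\pi/2+\zeta$, such that the following hold.
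\begin{itemize}
\item[(i)] We have $\int_{J_n}\|V_n-\gamma^{-1}\dot\Theta_n\psi_n\|_\infty\,d\tau\leq\zeta$ and $\int_{J_n\setminus[t_n,t_{n+1}]}\|V_n\|_\infty\,d\tau\leq\zeta$.
\item[(ii)] For $t\in[t_n,t_{n+1}]$ we have, on the respective bands,
\begin{gather*}
|X_{n+2}+p_n\sin\Theta_n\,\phi_{n+2}|\leq\zeta,\qquad|Y_{n+1}-q_n\sin\Theta_n|\leq\zeta,\\
|\eta^{-2}W_n-b_n(t)(\psi_n+\delta_n)|\leq\zeta_0,\qquad|b_n(t)-q_n'\sin\Theta_n|\leq\zeta,
\end{gather*}
where $b_n$ is scalar and $q_n,q_n'$ are constants with $|q_n|,|q_n'|\sim1$.
\item[(iii)] From the time $t_n+A_1\lambda_n^{-1}\log n$ onward, $|\Theta_n|\geq\pi/2-\zeta$. If $t_{n+1}\leq t_\dagger$, then $t_{n+1}$ is later than this time, and $\|X_n\|_\infty\lesssim\zeta$ after $t_{n+1}$.
\end{itemize}
\end{proposition}

\begin{proof}
We induct on $n$, and may assume $t_{n-1}\leq t_\dagger$. The errors claimed to be at most $\zeta$ and $\zeta_0$ will come out as $\tO(\zeta_0)$ and $\tO(n^{-2})$ respectively, so constants do not accumulate.

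By the induction hypothesis, \eqref{sys} and \eqref{crude}, we have $X_n=\pm p_{n-2}\phi_n+O(\zeta)$ on $[t_{n-1},t_n]$. In particular $|p_n|=|p_{n-2}|+O(\zeta)$ if $t_n\leq t_\dagger$. Since $\sum n^{-1.8}<\infty$, this gives the bound on $|p_n|$.

\emph{Step 1: the seed.} Let $y(\tau)$ be the mean of $Y_n$ over its band, and put $\kappa:=a_1a_2y^2$ and $G:=\exp\int^\tau\kappa$. Call a function \emph{slowly varying} if its extension by zero changes by $\tO(n^{-2})$ under translations of length $O(1/n)$. As long as $y=O(1)$ and $Y_n=y+O(\zeta)$, we have
\begin{equation}\label{K}
\|\mathcal K\|_{L^\infty\to L^\infty}\leq\kappa+O(\zeta),\qquad\mathcal K\Psi=\kappa\Psi+\tO(n^{-2})\quad\text{for slowly varying }\Psi.
\end{equation}
By the first bound, the propagator of $\mathcal K-\kappa$ has norm at most $2$ on $L^\infty$.

Suppose that $n>n_0$. Before $t_{n-1}$, both $\mathcal K$ and $\Sigma_n$ have size $n^{O(1)-A_0}$. On $[t_{n-1},t_n]$, property (ii) at level $n-1$ shows that \eqref{K} applies, and that
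$$\eta^{-2}\tilde W_{n-1}*\tilde W_{n-1}=c\,b_{n-1}^2\Gamma+O(\zeta_0),\qquad\Gamma(\theta):=\Gamma_{n-1}(\rho_n\theta/\rho_{n-1}),$$
with a constant $c\sim1$. Since $X_n$ is even up to $O(\zeta)$, Taylor expansion gives $X_n*\Gamma=(\int X_n)\Gamma+O(n^{-2})$. By construction, $\mu_n\Gamma=\psi_n+O(n^{-2})$. Hence \eqref{seed} becomes
$$\Sigma_n=s(\tau)\psi_n+O(\zeta_0),\qquad s=c'\sin^3\Theta_{n-1}+O(\zeta),$$
with $|c'|\sim1$. Moreover $\Sigma_n$ is slowly varying, because a translation of length $O(1/n)$ changes $X_{n+1}$ by $O(1/n)$ in $L^1$, and $\mu_n=n^{-2}$ near the edge of the band. Duhamel's formula for \eqref{lin} now gives
$$U/(\varepsilon G)=\int^\tau\Sigma_n/G+\tO(n^{-2})\qquad\text{for }t\leq t_n.$$
We have $\kappa=c''\sin^2\Theta_{n-1}+O(\zeta)$ with $c''\sim1$. Once $G\geq2$ we have $\int^\tau\kappa/G\geq1/2$, and then H\"older's inequality gives $|\int^\tau s/G|\gtrapprox1$. So at any time $t\leq t_n$ with $G\geq2$,
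\begin{equation}\label{shape}
U=b\,(\Psi+\tO(n^{-2})),\qquad\Psi=\psi_n+\tO(\zeta_0),\qquad\varepsilon G\lessapprox|b|\lessapprox\varepsilon G,
\end{equation}
for some scalar $b$ and slowly varying $\Psi$. For $n=n_0$ the same follows directly from \eqref{data} and \eqref{K}.

By (iii) at level $n-1$, or by \eqref{data}, we have $\kappa\gtrsim1$ from $\tau$-time $O(\log n)$ after $t_{n-1}$ until $t_n$. So if $t_{n-1}+T_n\leq\min(t_n,t_\dagger)$, then $G\geq\exp(c\log^2n)$ at that time for some $c>0$, and \eqref{shape} contradicts the energy bound. This proves the first claim.

From now on let $t_n\leq t_\dagger$. By Lemma \ref{wait}, $G(t_n)\geq2$, and \eqref{shape} holds at $t_n$ with $|b|=n^{-A_0+O(1)}$.

\emph{Step 2: the pulse.} Fix $\Psi$ at its value at $t_n$, and continue $b$ by $\dot b=\kappa b$. We argue by continuity, assuming that $y,b=O(1)$ and $Y_n=y+O(\zeta)$. Apart from $\mathcal KU$ and the damping, all terms in $\dot U$ have size $n^{O(1)}\sigma\leq n^{-9}|b|$. So \eqref{shape} persists after $t_n$, by \eqref{K}. Since $\Psi$ is slowly varying, \eqref{V} gives
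$$V_n=a_1yb\,\psi_n+\tO(\zeta_0).$$
After $t_n$, gate $n-1$ changes $Y_n$ by a total of $O(\zeta^2)$, by (i) and (iii). Put $\bar b:=\gamma b/a_2$. Then \eqref{sys} and \eqref{tune} give, on the band of $y_n$,
$$\dot Y_n=-a_1a_2\bar b^2y+\tO(\zeta_0),\qquad\partial_\tau\bar b=a_1a_2y^2\bar b,$$
with the error measured in $L^1_\tau L^\infty_\theta$. Thus $Y_n-y$ and $y^2+\bar b^2$ change by only $\tO(\zeta_0)$, which closes the continuity argument.

Suppose that $y(t_n)$ and $b$ are positive; the other cases differ only by signs. Then $y\geq-\tO(\zeta_0)$. The function $\Theta_n:=\int_{t_n}^t a_1a_2|y|\bar b\,d\tau$ is monotone and agrees with $\arg(y+i\bar b)$ up to $\tO(\zeta_0)$. This proves the first part of (i). Next, $\bar b$ grows exponentially until it is comparable to $1$, after which $y$ decays exponentially to size $\tO(\zeta_0)$. The rates are bounded below by an absolute constant, so this takes $\tau$-time at most $CA_0\log n$ with $C$ absolute. This proves the first part of (iii).

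If $M_n(t_\dagger)\geq n^{-4}$, then \eqref{shape} holds wherever the integrand in \eqref{read} is non-zero on the support of $dM_n$, and there $M_n=\|W_n\|_2$. Hence $R_n=c\Psi+\tO(n^{-2})$ with $c=1+\tO(\zeta_0)$. The truncation in $\Phi$ is then inactive, so $\psi_n+\delta_n=R_n$, and the claims about $W_n$ in (ii) hold with $b_n:=b/c$. If $M_n(t_\dagger)<n^{-4}$, then $b=O(n^{-5/2})$ throughout, and they hold with $b_n:=0$.

\emph{Step 3: the transfer.} At time $t_n$, the functions $X_{n+2}$ and $Y_{n+1}$ have size $n^{O(1)-A_0}$, by \eqref{crude}. On $[t_n,t_{n+1}]$, the other gates change $X_n,X_{n+2},Y_{n+1}$ by $O(\zeta^2)$, and $V_n*Y_{n+1}=\tO(n^{-3})$. The function $\psi_n$ equals $1$ on all the relevant sums of bands, and $\gamma=a_0\int\phi_n\int\phi_{n+2}$. So up to errors $\tO(\zeta_0)$ in $L^1_\tau L^\infty_\theta$, \eqref{sys} reduces to
$$\dot X_{n+2}=-\dot\Theta_n\langle X_n,\phi_n\rangle\phi_{n+2},\quad\dot X_n=\dot\Theta_n\langle X_{n+2},\phi_{n+2}\rangle\phi_n,\quad\dot Y_{n+1}=\frac{\dot\Theta_n\langle X_n,\phi_n\rangle}{\int\phi_{n+2}}.$$
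This is a rotation through the angle $\Theta_n$. It gives the rest of (ii), together with $X_n=p_n\cos\Theta_n\,\phi_n+O(\zeta)$.

In particular, $Y_{n+1}$ is bounded by an absolute constant up to $t_{n+1}$, and it is $n^{O(1)-A_0}$ before $t_n$. By \eqref{lin} at level $n+1$,
$$\|W_{n+1}(t)\|_\infty\leq n^{O(1)}\varepsilon\exp\big(C\lambda_n(t-t_n)_+\big)\qquad(t\leq t_{n+1})$$
with $C$ absolute. If $t_{n+1}\leq t_\dagger$, Lemma \ref{wait} then forces $\lambda_n(t_{n+1}-t_n)\geq(A_2/2C)\log n>A_1\log n$. So after $t_{n+1}$ we have $y=\tO(\zeta_0)$, and hence $\int\|V_n\|_\infty\,d\tau=\tO(\zeta_0)$ there. With \eqref{crude} this completes (i). By (i) at levels $n$ and $n-2$, the function $X_n$ changes by only $O(\zeta)$ after $t_{n+1}$, which completes (iii).
\end{proof}

\subsection{The primed components}

It remains to improve \eqref{boot}. Before $J_n$ this follows from Lemma \ref{env}(b). Note also that if $t_n>t_\dagger$, then (i) holds with $\Theta_n=0$, by \eqref{crude}. The triads \eqref{wire} contribute only $n^{O(1)}\chi^2$ to the primed components.

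Before $t_{n+1}$ we have $\|Y_{n+1}'\|_2\lesssim\chi$. Indeed, gate $n$ contributes $O(\chi)$ by (i), and gate $n+1$ contributes $n^{O(1)-A_0}\chi$. By Cauchy-Schwarz and \eqref{boot},
\begin{equation}\label{Yp}
\|Y_{n+1}'\|_1\lesssim n^{-3/2}\chi\ \text{ before }t_{n+1},\qquad\|Y_{n+1}'\|_1\lesssim n^{1.6}\chi\ \text{ at all times.}
\end{equation}
Since $X_n=O(n^{-1.8})$ after $t_{n+1}$, we get $\|H_n\|_2\lesssim\chi$ throughout. By \eqref{Vp},
$$-\langle\mathcal A_n(Y_n',W_n'),V_n'\rangle\leq\eta^{-4}\|H_n\|_2^2\lesssim n^6\chi^2.$$
Gate $n-1$ contributes a total of $O(\chi)$ to $Y_n'$. The energy estimate for the last line of \eqref{sys} therefore gives $\|Y_n'\|_2+\|W_n'\|_2\lessapprox n^3\chi$. This improves the second bound in \eqref{boot}.

By (i) and \eqref{Yp}, gate $n$ changes $X_n'$ and $X_{n+2}'$ by a total of $O(n^{-1/5}\chi)$ in $L^2$ outside $[t_n,t_{n+1}]$. Convolution with $a_0\gamma^{-1}\psi_n$ has norm $1$ between the $L^2$ spaces of the two bands. So on $[t_n,t_{n+1}]$, with errors of the same total size,
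$$\partial_\tau\|X_{n+2}'\|_2\leq\alpha_1|\dot\Theta_n|\,\|X_n'\|_2,\qquad\partial_\tau\|X_n'\|_2\leq\alpha_2|\dot\Theta_n|\,\|X_{n+2}'\|_2.$$
Let $\beta_n$ be the supremum of $\|X_n'\|_2$ over $t\leq\min(t_n,t_\dagger)$. Before $t_n$ we have $\|X_{n+2}'\|_2\lesssim n^{-1/5}\chi$. Comparison with the corresponding linear system and \eqref{contract} give
$$\beta_{n+2}\leq0.96\,\beta_n+O(n^{-1/5}\chi),\qquad\sup_{t\leq t_\dagger}\|X_n'\|_2\leq2\beta_n+O(n^{-1/5}\chi).$$
Also $\beta_n\lesssim n^{-1/5}\chi$ for $n=n_0,n_0+1$. The quantity $n^{-1/5}\chi$ changes by a factor $1+O(1/n)$ from one level to the next, so by induction $\|X_n'\|_2\lesssim n^{-1/5}\chi$ for all $n$. This improves the first bound in \eqref{boot}.

By smoothness, \eqref{boot} holds on all of $[0,1]$ for all sufficiently large $n$. Continuity now shows that $t_\dagger=t_*$. But then Proposition \ref{step} gives $t_{n_*}\leq t_*$, contradicting \eqref{stall}. Hence the solution blows up for some $\delta$, and Theorem \ref{blow} follows.

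\end{document}
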